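\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\LR}{\mathrm{LR}}
\newcommand{\Dist}{\mathrm{Dist}}
\newcommand{\mc}{\mathrm{mc}}
\newcommand{\chop}{\mathrm{chop}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}

\title{Hardness of robust subspace approximation\\ via first moments of partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the robust subspace approximation problem the input consists of points in $\R^d$ and an integer $k$, and one seeks a $k$-dimensional subspace that minimizes the sum of its Euclidean distances to the points. We prove that approximating the minimum within any constant factor is NP-hard, already for $k=d-1$. Unless NP has quasi-polynomial time algorithms, even a factor of $2^{(\log L)^{1-\e}}$ is unattainable in polynomial time, where $L$ is the input length. NP-hardness was previously known for a factor of $1+1/\mathrm{poly}(d)$. We obtain the same bounds for entrywise $\ell_1$ low rank approximation, for the inradius of a zonotope, and for the Euclidean distortion of a subspace of $\ell_1^N$. The main step is geometric: the cube $[-1,1]^n$ lies within Hausdorff distance $\e\sqrt n$ of a linear image of a central section of a cross-polytope of dimension $n^{O(1/\e^3)}$.
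\end{abstract}

\section{Introduction}

Robust subspace approximation is an optimization problem from statistics and machine learning, where it replaces principal component analysis for data that contain outliers~\cite{DZHZ,LM}. We are given points $b_1,\ldots,b_N\in\R^d$, arranged as the rows of a matrix $B$, and an integer $k$. The task is to find a $k$-dimensional linear subspace $F\subseteq\R^d$ for which $\sum_{i=1}^N\mathrm{dist}(b_i,F)$ is as small as possible, distances being Euclidean. When $k=d-1$ the subspace is determined by a unit normal, and the optimum equals
\begin{equation}\label{eq:lambda}
\lambda(B):=\min_{\|x\|_2=1}\|Bx\|_1 .
\end{equation}

The complexity of the problem depends strongly on the power $p$ to which the distances are raised. For $p=2$ it is solved by the singular value decomposition. For $p>2$, Deshpande, Tulsiani and Vishnoi~\cite{DTV} gave a constant factor approximation algorithm, and Guruswami, Raghavendra, Saket and Wu~\cite{GRSW} proved matching NP-hardness for hyperplanes. Much less is known in the robust case $p=1$. Clarkson and Woodruff~\cite{CW} found a $(1+\e)$-approximation algorithm whose running time is polynomial apart from a term $\exp(\mathrm{poly}(k/\e))$. They also proved that a factor of $1+1/\mathrm{poly}(d)$ is NP-hard. To the best of our knowledge this has remained the strongest NP-hardness result, and it does not exclude even a polynomial time approximation scheme. The known polynomial time algorithms, on the other hand, lose a polynomial factor when $k$ is large.

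Here we show that the problem has no constant factor approximation algorithm unless $\mathrm P=\mathrm{NP}$. We say that an algorithm approximates a quantity $Q\ge0$ within a factor $\alpha$ if its output lies in $[Q,\alpha Q]$, and we denote the length of its input by $L$.

\begin{theorem}\label{thm:main}
The following hold for the problem of computing $\lambda(B)$ for an integer matrix $B$.
\begin{enumerate}
\item[(i)] For every constant $C>1$, approximation within a factor $C$ is NP-hard.
\item[(ii)] For every $\e\in(0,1)$, no polynomial time algorithm achieves a factor $2^{(\log L)^{1-\e}}$, unless every problem in NP can be solved in quasi-polynomial time.
\item[(iii)] There is $c>0$ such that no polynomial time algorithm achieves a factor $L^{c/\log\log L}$, unless the Exponential Time Hypothesis~\cite{IP} is false.
\end{enumerate}
\end{theorem}

All our reductions are deterministic. As a first illustration, consider the zonotope $Z=\sum_i[-b_i,b_i]$. Its support function is $x\mapsto\|Bx\|_1$, so $\lambda(B)$ is the inradius of $Z$ and half of its width. Theorem~\ref{thm:main} therefore applies to both of these quantities.

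Two other well studied problems are closely related to~\eqref{eq:lambda}. The first is entrywise $\ell_1$ low rank approximation, which asks for
$$
\LR(H,k):=\min_{\mathrm{rank}(X)\le k}\ \sum_{i,j}|H_{ij}-X_{ij}| .
$$
Gillis and Vavasis~\cite{GV} proved that computing $\LR$ exactly is NP-hard. Song, Woodruff and Zhong~\cite{SWZ} gave approximation algorithms, and excluded a factor of $1+1/\mathrm{polylog}(L)$ under the Exponential Time Hypothesis. Constant factor hardness for this type of problem has relied on the Small Set Expansion Hypothesis of~\cite{RS}: see Ban et al.~\cite{BBB} for the $\ell_p$ version with $1<p<2$, and Mahankali and Woodruff~\cite{MW} for $p=1$.

The second problem is to compute the distortion of a linear subspace $Y\subseteq\R^N$, given by a basis:
$$
\Dist(Y):=\sqrt N\max_{y\in Y\setminus\{0\}}\frac{\|y\|_2}{\|y\|_1}.
$$
This parameter measures how far the corresponding section of the cross-polytope is from being round, and it controls sparse recovery by $\ell_1$ minimization~\cite{GLR}. Bhattiprolu, Guruswami, Lee and Ren~\cite{BGLR} proved, by a randomized reduction, that the smallest \emph{support} of a nonzero vector in $Y$ is NP-hard to approximate within any constant. They single out analytic notions of sparsity as a challenge for existing PCP techniques.

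\begin{theorem}\label{thm:further}
All three assertions of Theorem~\ref{thm:main} hold for $\LR(H,k)$ and for $\Dist(Y)$.
\end{theorem}

We now describe the proof. Since $1/\lambda(B)$ is the maximum of the Euclidean norm over $\{x:\|Bx\|_1\le1\}$, we are maximizing a positive semidefinite quadratic form over a section of a cross-polytope. Over the cube, such maximization is hard to approximate: it is the case of two labels in the kernel clustering problem of Khot and Naor~\cite{KN}, and it contains MAX CUT. The obstacle to a reduction is that an $\ell_1$ constraint favors vectors with a few very large coordinates, and these encode no cut. The next theorem removes the obstacle. We write $B_2^n$ for the Euclidean unit ball.

\begin{theorem}\label{thm:cube}
Let $\e\in(0,1)$ be a fixed rational number and let $n\ge4$ be a power of $4$. In time $n^{O(1/\e^3)}$ one can construct a rational matrix $T$, acting on pairs $(x,f)\in\R^n\times\R^\nu$, such that the set
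$$
K:=\{x\in\R^n:\ \|T(x,f)\|_1\le1\ \text{for some } f\in\R^\nu\}
$$
satisfies
\begin{equation}\label{eq:sandwich}
[-1,1]^n\subseteq K\subseteq[-1,1]^n+\e\sqrt n\,B_2^n .
\end{equation}
One also obtains an even integer $\Gamma\le(n/\e)^{O(1)}$ such that $\Gamma T$ is an integer matrix and $\|w\|_2\le\Gamma\|Tw\|_1$ for all $w$.
\end{theorem}

The main tool comes from~\cite{KN}. There, a partition of a probability space into labeled cells, or more generally a function with values in a simplex, is examined only through the first moments of its cells. Each label carries a vector, the objective combines the label vectors with the moments, and the extremal partitions consist of cones. Khot and Naor use this both to round a semidefinite program and to build a dictatorship test that sees only the first Fourier level. Tests of that kind, combined with linear constraints, also underlie~\cite{GRSW,BRS}.

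We use the same moments as a \emph{linear encoding}. The auxiliary variable $f$ is a signed version of a partition, it is charged its $\ell_1$ norm, and its first moments are required to reproduce a sample of the coordinates of $x$. The sample is divided into $O(\log n)$ blocks of geometrically growing sizes. Conical partitions show that every point of the cube can be encoded at cost $1$. In the other direction, a coordinate of size $u$ in a block of size $t$ forces a cost of order $u/\sqrt t$. One partition serves all the blocks at once, at the price of one bit of the label per block. This keeps the number of variables polynomial.

The blocks detect large coordinates in the manner of the sampling schemes of~\cite{IW,AKO} from the theory of data streams. Suppose that a fraction $\delta/u^2$ of the coordinates of $x$ equal $u\gg1$. If we take $D$ blocks of each size, then the blocks of size about $u^2$ contain about $D\delta$ of these coordinates, whatever the value of $u$. The contributions of different values of $u$ add up, and so the test controls the total Euclidean mass of the large coordinates.

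Theorem~\ref{thm:cube} gives hardness for some factor greater than $1$, which we amplify by tensor powers, as is done for matrix norms in~\cite{BGGLT}. The passage to low rank approximation combines first moments with the Borsuk--Ulam theorem. Apart from the latter, the only nonelementary result that we use is the hardness of MAX CUT in graphs of bounded degree.

\subsection{Open problems}

Our results leave the following questions unanswered.

\begin{question}
Does Theorem~\ref{thm:main} hold when $\|Bx\|_1$ is replaced by $\|Bx\|_p$ for a fixed $1<p<2$? Our proof is confined to $p=1$. It needs a polynomial number of labels, and only in $\ell_1$ is the cost of a convex combination of labels independent of their number. In particular we say nothing about the hypercontractive norms studied in~\cite{BBH,BGGLT}.
\end{question}

\begin{question}
The least singular value of $B$ approximates $\lambda(B)$ within a factor $\sqrt N$. Is a factor of $N^{c}$ NP-hard for some $c>0$?
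\end{question}

\begin{question}
The subspaces produced in the proof of Theorem~\ref{thm:further} have large distortion. Does the problem remain hard under the promise that the distortion is bounded by a constant?
\end{question}

\section{Preliminaries on first moments of partitions}\label{sec:moments}

We need a probability space of polynomial size that carries enough nearly independent signs. The following lemma is standard. The inequality in it is the fourth moment method~\cite{Berger}, which was applied to Grothendieck-type rounding in~\cite{AN}. Expectations over finite sets always refer to the uniform measure.

\begin{lemma}\label{lem:signs}
Let $R$ be a finite set, let $q\ge\max\{|R|,2\}$ be a power of $2$, and put $\Omega=\F_q^4$. In time $q^{O(1)}$ one can construct a map $s:\Omega\to\{-1,1\}^R$ such that
\begin{equation}\label{eq:khintchine}
\frac{\|y\|_2}{\sqrt3}\le\E|\langle s,y\rangle|\le\|y\|_2\qquad\text{for all } y\in\R^R .
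\end{equation}
\end{lemma}

\begin{proof}
Identify $R$ with a subset of $\F_q$ and fix a nonzero $\F_2$-linear map $\phi:\F_q\to\F_2$. Set
$$
s_r(\omega)=(-1)^{\phi(\omega_0+\omega_1r+\omega_2r^2+\omega_3r^3)} .
$$
By polynomial interpolation, any four of the $s_r$ are independent uniform signs. Hence $S=\langle s,y\rangle$ satisfies $\E S^2=\|y\|_2^2$ and $\E S^4\le3\|y\|_2^4$. The upper bound follows from the Cauchy--Schwarz inequality. The lower bound follows from H\"older's inequality $\E S^2\le(\E|S|)^{2/3}(\E S^4)^{1/3}$.
\end{proof}

Suppose now that $R$ is divided into nonempty blocks $R_1,\ldots,R_m$. Give the block $R_b$ the weight
\begin{equation}\label{eq:kappa}
\kappa_b:=\begin{cases}1&\text{if }|R_b|=1,\\ 2\sqrt{|R_b|}&\text{if }|R_b|>1.\end{cases}
\end{equation}
For $r\in R$ let $b(r)$ be the index of its block, and write $\kappa(r)=\kappa_{b(r)}$. Our labels are the elements of $\Sigma:=\{-1,1\}^m$. The label $\sigma$ carries the vector $v_\sigma\in\R^R$ given by $v_\sigma(r)=\kappa(r)\sigma_{b(r)}$.

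For a function $f=(f_\sigma)_{\sigma\in\Sigma}:\Omega\to\R^\Sigma$, the first moment of $f_\sigma$ is the vector $\E[f_\sigma s]\in\R^R$. We combine these moments with the label vectors to get $Mf\in\R^R$, and we assign to $f$ a cost $\|f\|$:
\begin{equation}\label{eq:M}
(Mf)_r:=\sum_{\sigma\in\Sigma}v_\sigma(r)\,\E[f_\sigma s_r],\qquad\qquad\|f\|:=\E\sum_{\sigma\in\Sigma}|f_\sigma| .
\end{equation}
Since $|v_\sigma(r)s_r|=\kappa(r)$, every $f$ satisfies
\begin{equation}\label{eq:coordinate}
|(Mf)_r|\le\kappa(r)\|f\|\qquad\text{for all } r\in R .
\end{equation}

Let $\mathcal P$ be the convex set of those $f$ for which $f_\sigma\ge0$ and $\sum_\sigma f_\sigma=1$ pointwise. Its elements have cost $1$, and it contains the indicator of every partition $\{A_\sigma\}_{\sigma\in\Sigma}$ of $\Omega$. As in~\cite[Section~2]{KN}, the extremal elements of $M(\mathcal P)$ come from partitions into cones. This yields the following lemma.

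\begin{lemma}\label{lem:encode}
We have $[-1,1]^R\subseteq M(\mathcal P)$.
\end{lemma}

\begin{proof}
The set $M(\mathcal P)$ is compact and convex, and the support function of the cube is $\|\cdot\|_1$. By the separation theorem it suffices to find, for each $y\in\R^R$, some $f\in\mathcal P$ with $\langle y,Mf\rangle\ge\|y\|_1$.

Let $y^b$ be the vector that agrees with $y$ on $R_b$ and vanishes elsewhere. For every $f$,
$$
\langle y,Mf\rangle=\E\sum_{\sigma\in\Sigma}f_\sigma\sum_{b=1}^m\kappa_b\sigma_b\langle s,y^b\rangle .
$$
Take $f$ to be the indicator of the conical partition
$$
A_\sigma=\{\omega\in\Omega:\ \mathrm{sign}\langle s(\omega),y^b\rangle=\sigma_b\ \text{for all } b\},
$$
where $\mathrm{sign}(0)=1$. Then $\langle y,Mf\rangle=\sum_b\kappa_b\E|\langle s,y^b\rangle|$. If $|R_b|=1$, the $b$-th term equals $\|y^b\|_1$. Otherwise, by~\eqref{eq:khintchine} and the Cauchy--Schwarz inequality, it is at least
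$$
\frac{2}{\sqrt3}\sqrt{|R_b|}\,\|y^b\|_2\ge\|y^b\|_1 .
$$
Summing over $b$ completes the proof.
\end{proof}

\section{Approximating the cube by sections of the cross-polytope}\label{sec:cube}

In this section we prove Theorem~\ref{thm:cube}. Write $n=4^J$ and set
$$
\eta:=\frac\e2,\qquad\tau:=1+\eta,\qquad D:=\left\lceil\frac{512}{\e^3}\right\rceil .
$$
Since $\tau\le3/2$, we have
\begin{equation}\label{eq:D}
D\ge\frac{16\tau^3}{\eta^3}>\frac\tau\eta .
\end{equation}

\subsection{Choosing the blocks and the sample}

Let $R$ consist of $D$ blocks of size $4^j$ for each $j\in\{0,1,\ldots,J\}$. Then $n\le|R|\le\frac43Dn$. The number of blocks is $m=D(J+1)\le2DJ$, so the number of labels is $|\Sigma|=2^m\le n^D$. By~\eqref{eq:kappa}, the blocks with $j=0$ have weight $1$, and those with $j\ge1$ have weight $2^{j+1}$. Let $q$ be the least power of $2$ with $q\ge|R|$, and take $\Omega$, $s$ and $M$ as in Section~\ref{sec:moments}.

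The block sizes were chosen so that the number of positions of weight less than $u$ grows quadratically in $u$.

\begin{lemma}\label{lem:count}
Let $W(u):=|\{r\in R:\ \kappa(r)<u\}|$. If $1<u\le2^{J+2}$ then $W(u)\ge Du^2/16$. If $u>2^{J+2}$ then $W(u)\ge Dn$.
\end{lemma}

\begin{proof}
For $1<u\le4$, the singleton blocks give $W(u)\ge D\ge Du^2/16$. For $2^{j+1}<u\le2^{j+2}$ with $1\le j\le J$, the blocks of size $4^j$ give $W(u)\ge D4^j\ge Du^2/16$. For $u>2^{J+2}$, the blocks of size $4^J$ give $W(u)\ge Dn$.
\end{proof}

Next we assign a random coordinate of $x$ to each position in $R$. Since $n$ divides $q$, we may fix a map $\psi:\F_q\to\{1,\ldots,n\}$ whose fibers have equal size. Recall that $R\subseteq\F_q$. Let $\mathcal H$ be the family of the $q^2$ maps
$$
h(r)=\psi(\alpha r+\beta),\qquad(\alpha,\beta)\in\F_q^2,
$$
counted with multiplicity. For a uniformly random $h\in\mathcal H$, the variables $\{h(r)\}_{r\in R}$ are pairwise independent and uniform on $\{1,\ldots,n\}$. For $x\in\R^n$ we write $x\circ h=(x_{h(r)})_{r\in R}$.

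\subsection{The matrix $T$}

The auxiliary variable is a family $f=(f^h)_{h\in\mathcal H}$ of functions $f^h:\Omega\to\R^\Sigma$, so $\nu=q^6|\Sigma|$. The coordinates of $T(x,f)$ are the numbers
$$
q^{-6}f^h_\sigma(\omega)\qquad\text{and}\qquad q^{-2}\big((Mf^h)_r-x_{h(r)}\big),
$$
where $h\in\mathcal H$, $\sigma\in\Sigma$, $\omega\in\Omega$ and $r\in R$. Thus
\begin{equation}\label{eq:T}
\|T(x,f)\|_1=\E_h\Big[\|f^h\|+\|Mf^h-x\circ h\|_1\Big].
\end{equation}
The matrix $T$ can be written down in time $n^{O(D)}$. All the weights $\kappa(r)$ are integers, so $q^6T$ is an integer matrix.

\begin{lemma}\label{lem:lower}
For all $x$ and $f$ we have
$$
\|T(x,f)\|_1\ge\E_h\max_{r\in R}\frac{|x_{h(r)}|}{\kappa(r)} .
$$
\end{lemma}

\begin{proof}
By~\eqref{eq:coordinate}, $|x_{h(r)}|\le\kappa(r)\|f^h\|+\|Mf^h-x\circ h\|_1$ for every $h$ and $r$. Divide by $\kappa(r)\ge1$, take the maximum over $r$, and average over $h$.
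\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Let $x\in[-1,1]^n$. For every $h$ we have $x\circ h\in[-1,1]^R$, so Lemma~\ref{lem:encode} provides $f^h\in\mathcal P$ with $Mf^h=x\circ h$. By~\eqref{eq:T}, $\|T(x,f)\|_1=1$. This proves the first inclusion in~\eqref{eq:sandwich}.

For the second inclusion, suppose that $\|T(x,f)\|_1\le1$. Consider the random variable
$$
U(h):=|\{r\in R:\ |x_{h(r)}|>\tau\kappa(r)\}|,
$$
whose mean is
\begin{equation}\label{eq:mu}
\mu:=\E U=\frac1n\sum_{i=1}^nW\left(\frac{|x_i|}{\tau}\right).
\end{equation}
We claim that $\mu\le\tau/\eta$, and we may assume that $\mu>0$. As $U$ is a sum of pairwise independent indicators, its variance is at most $\mu$. Chebyshev's inequality gives $\Pr[U=0]\le1/\mu$. By Lemma~\ref{lem:lower},
$$
1\ge\tau\Pr[U>0]\ge\tau\left(1-\frac1\mu\right),
$$
which rearranges to the claim.

If $|x_i|/\tau>2^{J+2}$ for some $i$, then~\eqref{eq:mu} and Lemma~\ref{lem:count} give $\mu\ge D$. This is impossible by~\eqref{eq:D}. Hence the first case of Lemma~\ref{lem:count} applies to every $i$ with $|x_i|>\tau$, and
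$$
\frac1n\sum_{i:\,|x_i|>\tau}x_i^2\le\frac{16\tau^2}{D}\,\mu\le\frac{16\tau^3}{\eta D}\le\eta^2 .
$$
A coordinate with $|x_i|\le\tau$ is within $\eta$ of $[-1,1]$. The squared distance from $x$ to the cube is therefore at most
$$
\eta^2n+\sum_{i:\,|x_i|>\tau}x_i^2\le2\eta^2n\le\e^2n .
$$
This proves~\eqref{eq:sandwich}.

Finally, put $\Gamma=2q^6$ and let $w=(x,f)$ be arbitrary. The absolute values of the coordinates of $f$ sum to at most $q^6\|Tw\|_1$. If $r$ belongs to a singleton block, Lemma~\ref{lem:lower} gives $\|x\|_1/n=\E_h|x_{h(r)}|\le\|Tw\|_1$. Consequently $\|w\|_2\le\|w\|_1\le(q^6+n)\|Tw\|_1\le\Gamma\|Tw\|_1$.
\end{proof}

\subsection{Both a section and a projection are needed}

The body $K$ is obtained from a cross-polytope by taking a section and then projecting away $f$. Neither operation would suffice alone. The next proposition is not used in the sequel.

\begin{proposition}
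Suppose that $K\subseteq\R^n$ satisfies~\eqref{eq:sandwich} with $\e\le1$.
\begin{enumerate}
\item[(a)] If $K$ is the convex hull of $N$ points, then $N\ge e^{n/8}$.
\item[(b)] If $K=\{x:\|Tx\|_1\le1\}$ for some matrix $T$, then $\e\ge1/\sqrt3-1/\sqrt n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The $N$ points have Euclidean norm at most $2\sqrt n$. For every $y\in\{-1,1\}^n$, one of them has inner product at least $n$ with $y$, because $y\in K$. By Hoeffding's inequality, each point does so for at most an $e^{-n/8}$ fraction of the vectors $y$.

(b) Let $t_j$ be the rows of $T$, and let $s$ be as in Lemma~\ref{lem:signs} with $R=\{1,\ldots,n\}$. By~\eqref{eq:khintchine} and the triangle inequality in $\ell_2^n$,
$$
1\ge\E\|Ts\|_1\ge\frac1{\sqrt3}\sum_j\|t_j\|_2\ge\frac1{\sqrt3}\Big(\sum_{i=1}^n\|Te_i\|_1^2\Big)^{1/2}.
$$
Hence $\sqrt{n/3}\,e_i\in K$ for some $i$. The distance from this point to the cube is at least $\sqrt{n/3}-1$.
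\end{proof}

\section{Hardness of robust subspace approximation}\label{sec:hardness}

For a graph $G=(V,E)$, let $\mc(G)$ denote the largest number of edges in a cut. Recall that $\mc(G)\ge|E|/2$. Our starting point is a well known consequence of the PCP theorem~\cite{ALMSS} and the reductions of Papadimitriou and Yannakakis~\cite{PY}. Explicit constants appear in~\cite{BK}.

\begin{theorem}\label{thm:maxcut}
There are $\Delta\in\mathbb N$ and $\delta_0>0$ such that, by a polynomial time reduction from 3SAT, it is NP-hard to approximate $\mc(G)$ within a factor $1+\delta_0$ for graphs $G$ whose degrees lie in $\{1,\ldots,\Delta\}$.
\end{theorem}

\subsection{The reduction from MAX CUT}

\begin{proposition}\label{prop:reduction}
Fix $\Delta\in\mathbb N$ and a rational $\e\in(0,1)$. Given a graph $G$ with degrees in $\{1,\ldots,\Delta\}$ and at least $2/\e^2$ edges, one can construct in polynomial time an integer matrix $B$ such that
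$$
\sqrt{\mc(G)}\le\frac1{\lambda(B)}\le\big(1+4\e\sqrt\Delta\big)\sqrt{\mc(G)} .
$$
\end{proposition}

The proof occupies the rest of this subsection.

\subsubsection*{The instance}

Let $n$ be the least power of $4$ with $n\ge|V|$, and regard $V$ as a subset of $\{1,\ldots,n\}$. Then $n\le4|V|\le8|E|\le16\,\mc(G)$. Orient the edges arbitrarily, and define $A:\R^n\to\R^E$ by $(Ax)_{ij}=(x_i-x_j)/2$. A convex function attains its maximum over the cube at a vertex, and the degrees are at most $\Delta$. Therefore
\begin{equation}\label{eq:A}
\max_{x\in[-1,1]^n}\|Ax\|_2^2=\mc(G),\qquad\qquad\|Ax\|_2^2\le\frac\Delta2\|x\|_2^2\quad\text{for all } x\in\R^n .
\end{equation}
Let $T$, $\Gamma$ and $K$ be given by Theorem~\ref{thm:cube}. The matrix $B$ acts on triples $\xi=(u,x,f)\in\R^E\times\R^n\times\R^\nu$ by
$$
B\xi:=\big(\Gamma T(x,f),\ u-\Gamma Ax\big).
$$
Its entries are integers, since $\Gamma$ is even and $\Gamma T$ is an integer matrix. The factor $\Gamma$ ensures that $x$ and $f$ contribute little to the Euclidean norm of $\xi$.

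\subsubsection*{Completeness}

Let $x\in\{-1,1\}^n$ describe a maximum cut. Since $x\in K$, there is $f$ with $\|T(x,f)\|_1\le1$. The vector $\xi=(Ax,\,x/\Gamma,\,f/\Gamma)$ satisfies $\|B\xi\|_1\le1$ and $\|\xi\|_2\ge\|Ax\|_2=\sqrt{\mc(G)}$. Hence $\lambda(B)\le1/\sqrt{\mc(G)}$.

\subsubsection*{Soundness}

Put $\rho:=\sup_{x\in K}\|Ax\|_2$. By~\eqref{eq:sandwich} and~\eqref{eq:A},
$$
1\le\rho\le\sqrt{\mc(G)}+\e\sqrt{\Delta n/2}\le\big(1+\e\sqrt{8\Delta}\big)\sqrt{\mc(G)} .
$$
Let $\xi=(u,w)$ be arbitrary, with $w=(x,f)$. The matrix $T$ is injective, so by homogeneity $\|Ax\|_2\le\rho\|Tw\|_1$. It follows that
$$
\|u\|_2\le\|\Gamma Ax\|_2+\|u-\Gamma Ax\|_1\le\rho\|\Gamma Tw\|_1+\|u-\Gamma Ax\|_1\le\rho\|B\xi\|_1 .
$$
Moreover $\|w\|_2\le\Gamma\|Tw\|_1\le\|B\xi\|_1$. Thus $\|\xi\|_2\le(\rho+1)\|B\xi\|_1$, which means that $1/\lambda(B)\le\rho+1$. The assumption $|E|\ge2/\e^2$ gives $1\le\e\sqrt{\mc(G)}$. Since $1+\sqrt{8\Delta}\le4\sqrt\Delta$, Proposition~\ref{prop:reduction} follows.\qed

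\subsection{Amplifying the gap}

The next lemma is proved by the classical argument for tensorizing $p\to q$ norms with $p\le q$; compare~\cite{Beckner,BGGLT}.

\begin{lemma}\label{lem:tensor}
For all matrices $B$ and $B'$ we have $\lambda(B\otimes B')=\lambda(B)\lambda(B')$.
\end{lemma}

\begin{proof}
The tensor product of two minimizers gives the inequality $\le$. For the converse, view a vector in the domain of $B\otimes B'$ as a matrix $X$ with columns $X_j$. Its image is $BX(B')^{\mathsf T}$, and the $i$-th row of this image is $B'X^{\mathsf T}b_i$, where $b_i$ is the $i$-th row of $B$. By the definition of $\lambda$ and the triangle inequality in $\ell_2$,
\begin{align*}
\sum_i\|B'X^{\mathsf T}b_i\|_1&\ge\lambda(B')\sum_i\Big(\sum_j\langle b_i,X_j\rangle^2\Big)^{1/2}\\
&\ge\lambda(B')\Big(\sum_j\|BX_j\|_1^2\Big)^{1/2}\ge\lambda(B')\lambda(B)\Big(\sum_j\|X_j\|_2^2\Big)^{1/2}.\qedhere
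\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Delta$ and $\delta_0$ from Theorem~\ref{thm:maxcut}, and fix $\delta>0$ with $(1+\delta)^4<1+\delta_0$. Apply Proposition~\ref{prop:reduction} with a parameter so small that its error factor is at most $1+\delta$. Graphs with too few edges are handled by exhaustive search. An approximation of $\lambda(B)$ within a factor $1+\delta$ then determines $\mc(G)$ within a factor $(1+\delta)^4$.

Start from a 3SAT formula with $v$ variables, where $v$ is large, and let $B$ be the resulting matrix. There is an absolute constant $a\ge1$ such that for every $t\in\mathbb N$ the matrix $B^{\otimes t}$ has length at most $v^{at}$, and it can be computed in time $v^{O(t)}$. Suppose that a polynomial time algorithm approximates $\lambda$ within a factor $\alpha(L)$, where $\alpha$ is eventually nondecreasing. Run it on $B^{\otimes t}$ and take the $t$-th root of its output. By Lemma~\ref{lem:tensor}, this decides the formula in time $v^{O(t)}$, provided that
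\begin{equation}\label{eq:condition}
\alpha(v^{at})\le(1+\delta)^t .
\end{equation}

In case (i), a sufficiently large constant $t$ satisfies~\eqref{eq:condition}, and the running time is polynomial.

In case (ii), take $t=\lceil(\log v)^{2/\e}\rceil$. Then $(at\log v)^{1-\e}=o(t)$, so~\eqref{eq:condition} holds for large $v$. The running time is quasi-polynomial.

In case (iii), take $t=\lceil\sqrt v\,\rceil$. Then $\log\log(v^{at})\ge\log t\ge\frac12\log v$, and hence $\log\alpha(v^{at})\le2act$. So~\eqref{eq:condition} holds if $c$ is small enough. The running time is $2^{O(\sqrt v\log v)}$, contrary to the Exponential Time Hypothesis.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} also holds when affine hyperplanes are allowed. Replace each point $b_i$ by the two points $\pm b_i$. Since $|z-c|+|z+c|\ge2|z|$ for all $z,c\in\R$, the optimum over affine hyperplanes equals $2\lambda(B)$.
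\end{remark}

\section{Low rank approximation and distortion}\label{sec:further}

In this section we deduce Theorem~\ref{thm:further} by reducing $\lambda(B)$ to each of the two problems with a constant loss. Throughout, $B$ is an $N\times d$ integer matrix with $d\ge2$ and rows $b_1,\ldots,b_N$.

For low rank approximation we use rank $d-1$, as was done for $1<p<2$ in~\cite{BBB}. Let $s:\Omega\to\{-1,1\}^d$ be given by Lemma~\ref{lem:signs} with $q<2d$. Define the $N\times|\Omega|$ matrix
$$
H_{i\omega}:=\frac{\langle b_i,s(\omega)\rangle}{|\Omega|} .
$$
Thus $H$ applies $B$ to the first moment of a function: $Hy=B\,\E[ys]$ for every $y:\Omega\to\R$. The topological step in the next proof is a familiar way of bounding widths from below; see~\cite{Pinkus}.

\begin{proposition}\label{prop:lowrank}
We have $\lambda(B)/\sqrt3\le\LR(H,d-1)\le\lambda(B)$.
\end{proposition}

\begin{proof}
Let $x$ be a unit vector attaining $\lambda(B)$, and set
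$$
X_{i\omega}=\frac{\big\langle b_i-\langle b_i,x\rangle x,\ s(\omega)\big\rangle}{|\Omega|} .
$$
The vectors $b_i-\langle b_i,x\rangle x$ lie in $x^\perp$, so $X$ has rank at most $d-1$. By~\eqref{eq:khintchine},
$$
\sum_{i,\omega}|H_{i\omega}-X_{i\omega}|=\|Bx\|_1\,\E|\langle x,s\rangle|\le\lambda(B).
$$

Conversely, let $X$ be any matrix of rank at most $d-1$, and fix $\theta>0$. Write $\chop(z)=\max\{-1,\min\{1,z\}\}$. For $x\in S^{d-1}$ define
$$
y_x(\omega):=\chop\left(\frac{\langle x,s(\omega)\rangle}{\theta}\right).
$$
The map $x\mapsto Xy_x$ is continuous and odd, and takes values in a linear space of dimension at most $d-1$. The Borsuk--Ulam theorem states that such a map on $S^{d-1}$ has a zero. Fix $x$ with $Xy_x=0$.

Every real $z$ satisfies $z\,\chop(z/\theta)\ge|z|-\theta$. Together with~\eqref{eq:khintchine}, this gives
$$
\|\E[y_xs]\|_2\ge\E\big[y_x\langle x,s\rangle\big]\ge\frac1{\sqrt3}-\theta .
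$$
Since $|y_x|\le1$ pointwise,
$$
\sum_{i,\omega}|H_{i\omega}-X_{i\omega}|\ge\|(H-X)y_x\|_1=\big\|B\,\E[y_xs]\big\|_1\ge\lambda(B)\left(\frac1{\sqrt3}-\theta\right).
$$
Letting $\theta\to0$ finishes the proof.
\end{proof}

We turn to distortion, and assume that $\lambda(B)>0$. The least singular value of $B$ lies between $\lambda(B)/\sqrt N$ and $\lambda(B)$, and it can be approximated within a factor $2$ in polynomial time. We can therefore compute a rational number $\gamma$ with
\begin{equation}\label{eq:gamma}
d\le\gamma\lambda(B)\le2d\sqrt N .
\end{equation}
Put $P=4d^2N$ and $N'=d+PN$. Let $Y\subseteq\R^{N'}$ be the range of the linear map
$$
y(x):=\Big(x,\ \underbrace{\tfrac\gamma PBx,\ldots,\tfrac\gamma PBx}_{P\text{ times}}\Big).
$$

\begin{proposition}\label{prop:distortion}
We have
$$
\frac1{2\gamma\lambda(B)}\le\frac{\Dist(Y)}{\sqrt{N'}}\le\frac2{\gamma\lambda(B)} .
$$
\end{proposition}

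\begin{proof}
For a unit vector $x\in\R^d$,
$$
\|y(x)\|_1=\|x\|_1+\gamma\|Bx\|_1,\qquad\qquad1\le\|y(x)\|_2\le1+\frac{\gamma}{\sqrt P}\|Bx\|_1 .
$$
Using~\eqref{eq:gamma}, we get
$$
\frac{\|y(x)\|_2}{\|y(x)\|_1}\le\frac1{\gamma\lambda(B)}+\frac1{\sqrt P}\le\frac2{\gamma\lambda(B)} .
$$
If $x$ attains $\lambda(B)$, then $\|y(x)\|_1\le\sqrt d+\gamma\lambda(B)\le2\gamma\lambda(B)$, which gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:further}]
Apply Proposition~\ref{prop:lowrank} or Proposition~\ref{prop:distortion} to the matrix $B^{\otimes t}$ from the proof of Theorem~\ref{thm:main}, for which $\lambda(B^{\otimes t})>0$. The new instance is computed in time $v^{O(t)}$, and its value determines $\lambda(B^{\otimes t})$ within a factor $4$. Condition~\eqref{eq:condition} is thus replaced by $4\alpha(v^{a't})\le(1+\delta)^t$ for another absolute constant $a'$. The same three choices of $t$ satisfy it, with a larger constant $t$ in case (i) and a smaller $c$ in case (iii).
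\end{proof}

\end{document}
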